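# Smooth lattice coverings of nearly linear density, and list decoding of lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every convex body in $\mathbb R^n$ has a lattice covering of density $n(\log n)^{O(1)}$ in which every point is covered $1+o(1)$ times the average number of times. The best previous bound was $O(n^2)$, and the new bound is optimal up to the power of the logarithm. We also prove the conjecture of Zhang and Vatedka that lattice codes achieve list size $O(\delta^{-1}\log\delta^{-1})$ at gap $\delta$ to capacity.

## 1. Introduction

### Smooth coverings

A convex body $K\subset\mathbb R^n$ and a lattice $L$ form an *$\eta$-smooth covering* of density $V=\operatorname{vol}K/\det L$ if
$$\bigl|\,|K\cap(x+L)|-V\bigr|\le\eta V\qquad\text{for every }x\in\mathbb R^n .$$
The problem, suggested by Klartag, is to make $V$ small. For fixed $\eta\in(0,1)$ the following was known.

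- Ordentlich, Regev and Weiss [ORW] obtained $V=O(n^3)$. For non-lattice arrangements they obtained $O(n\log n)$.
- Lund [Lu] obtained $V=O(n^2)$, using a Furstenberg estimate of Kumar and Mon [KM]. He also showed that no finite-field hashing bound for arbitrary sets can give $o(n^2)$ through the reduction of [ORW].
- Li and Liu [LL] showed that some bodies need density $\Omega(n\log n)$ even for an ordinary lattice covering.

Nearly linear upper bounds are known for ordinary lattice coverings [LL, OA], but they assert only that each point is covered at least once.

**Theorem 1.** There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\ge n_0$ and $\log n\le\ell\le n^c$. For every convex body $K\subset\mathbb R^n$ with $\operatorname{vol}K\ge n\ell^{32}$, there is a lattice $L$ of determinant one such that
$$\bigl|\,|K\cap(x+L)|-\operatorname{vol}K\bigr|\le\frac{\operatorname{vol}K}{\ell}\qquad\text{for every }x\in\mathbb R^n .$$

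Thus the worst-case density of smooth lattice coverings is $n^{1+o(1)}$. The exponent 32 is not optimized, and the correct power of $\log n$ remains open. Our lattice is not Haar distributed. For Haar-random lattices, Lund's bound is not improved here.

### List decoding

Zhang and Vatedka [ZV] proved that lattice codes at gap $\delta$ to the list-decoding capacity $\frac12\log(P/N)$ achieve list size $2^{O(\delta^{-1}\log^2\delta^{-1})}$. They conjectured that $O(\delta^{-1}\log\delta^{-1})$ is achievable, as it is for random spherical codes. For Haar-random lattices they obtained a polynomial bound conditional on a number-theoretic conjecture. The estimate of [KM], over a field of size about $1/\delta$, suggests a bound $O(\delta^{-2})$, although I have not seen this written down.

**Theorem 2.** There are absolute constants $C,n_0$ with the following property. Let $n\ge n_0$ and $n^{-1/4}\le\delta\le1/2$, and let $K\subset\mathbb R^n$ be a convex body with $\operatorname{vol}K\le e^{-\delta n}$. With probability at least $1-2n^2e^{-n}$, a Haar-random lattice of determinant one has at most $C\delta^{-1}\log\delta^{-1}$ points in every translate of $K$.

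This proves the conjecture. Indeed, scale the lattice so that the noise ball of radius $\sqrt{nN}$ has volume $e^{-\delta n}\det L$. By averaging, some coset has at least $(P/N)^{n/2}e^{-\delta n}$ points in the ball of radius $\sqrt{nP}$, and these points form the required code.

### Method

Tan and Hayashi [TH] study the uncertainty that remains after hashing. Reduction modulo $L$ hashes a uniform point of $K$, and the buckets are the sets $K\cap(x+L)$. Theorem 1 says that the remaining uncertainty, of every Rényi order and for every hash value, is $\log\operatorname{vol}K+O(1/\ell)$.

Using Merhav's type class enumerator method, [TH, Appendix B] splits a bucket into classes. Classes with large expected count concentrate, and classes with small expected count are governed by a first moment. That argument needs a fully independent hash. Our proof for lattices has a similar division, with two new steps.

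1. **Sparse classes (§§2–3).** We enumerate tuples by their *type*, meaning their lattice of integer relations. A matroid argument then shows that, in every bucket, a set of small rank has few points. Bounding size by rank is also the strategy of [GHK] for linear codes.
2. **Dense classes (§§4–6).** We slice a bucket in many independent ways. In each slicing, the slices with an abnormal count carry a small fraction of the weight. We pass those slices to the next slicing and continue until only a sparse class is left.

The layered lattices we use go back to Rogers [R59]. Combining them with Gaussian marginals and Boolean cubes is due to Li and Liu [LL], who used this for ordinary coverings.

### Conventions and quoted results

Logarithms are natural, $n$ is sufficiently large, and implicit constants are absolute. Throughout,
$$\log n\le\ell\le n^c,\qquad c=\min(1/100,\,c_1/4),\qquad M=e^{\ell^4},$$
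with $c_1$ as in (E4). The standard Gaussian density on $\mathbb R^k$ is $\gamma_k$. A body is *isotropic* if its uniform measure has mean zero and identity covariance.

**(E1)** (Siegel, Rogers [R55].) Let $L_0\subset\mathbb R^d$ be Haar-random of determinant one, let $s<d$, and let $\Phi\ge0$ be measurable on $(\mathbb R^d)^s$. The expected sum of $\Phi$ over linearly independent $s$-tuples in $L_0$ is $\int\Phi$.

**(E2)** [BLL] For a real matrix $U$ and sets $S_i\subset\mathbb R^d$ of finite volume, the volume of $\{\xi\in(\mathbb R^d)^r:\sum_aU_{ia}\xi_a\in S_i\text{ for all }i\}$ does not decrease when each $S_i$ is replaced by the centered ball of the same volume.

**(E3)** [BV] A primitive lattice $\Gamma\subset\mathbb Z^t$ of rank $j$ contains $j$ independent vectors whose sup norms have product at most $\det\Gamma$.

**(E4)** [EK] There is an absolute $c_1>0$ such that, for $k\le n^{c_1}$, every isotropic convex body in $\mathbb R^n$ has a $k$-dimensional marginal density $w$ with $|w(z)/\gamma_k(z)-1|\le n^{-c_1}$ for all $|z|\le n^{c_1}$.

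**(E5)** An isotropic convex body contains the centered unit ball and lies in the centered ball of radius $n+1$ [KLS]. A convex body $C\subset\mathbb R^d$ satisfies $\operatorname{vol}(C-C)\le4^d\operatorname{vol}C$ [RS].

## 2. The random lattice and its types

Write $\mathbb R^n=\mathbb R^d\times\mathbb R^k$ with $0\le k\le n/10$. Call the two factors horizontal and vertical, and let $\pi$ be the vertical projection. Put $K_z=\{x:(x,z)\in K\}$.

Fix a lattice $\Lambda\subset\mathbb R^k$. Let $L_0\subset\mathbb R^d$ be Haar-random of determinant one, and let $\mathbb T=\mathbb R^d/L_0$, with Haar probability measure $\mu$. Given $L_0$, choose a uniformly random homomorphism $\phi:\Lambda\to\mathbb T$, and set
$$L=\{(x,z):z\in\Lambda,\ x+L_0=\phi(z)\}.$$
This lattice has determinant $\det\Lambda$. For $k=0$ it is a Haar-random lattice.

Given $L_0$, the values of $\phi$ at $a$ linearly independent vectors are independent and uniform. This holds because $\mathbb T$ is divisible, so the evaluation map $\operatorname{Hom}(\Lambda,\mathbb T)\to\mathbb T^a$ is onto.

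Give $G_y=\mathbb R^d\times(y+\Lambda)$ the product of Lebesgue measure and counting measure.

**Lemma 3.** For $s<d$ and $\Phi\ge0$ on $G_0^s$, the expected sum of $\Phi$ over linearly independent $s$-tuples in $L$ is $\int_{G_0^s}\Phi$.

*Proof.* Fix the vertical parts of the tuple. The action of $GL_s(\mathbb Z)$ permutes the independent tuples in $L$ and preserves Lebesgue measure. So we may assume that the first $a$ vertical parts are independent and the others are zero. The tuple is then independent exactly when its last $s-a$ vectors, which lie in $L_0$, are independent. Averaging over $\phi$ gives Lebesgue measure in the first $a$ horizontal variables, and (E1) gives it in the others. ∎

Call a convex body $K\ni0$ **tame** if

- every coset of $\Lambda$ has at most $M$ points in $\pi(2K)$;
- $\operatorname{vol}_dK_z\le M$ for all $z$;
- $\operatorname{vol}K\ge\det\Lambda$.

For $k=0$, every body of volume one containing $0$ is tame. In §§2–4, $K$ is a fixed tame body.

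Let $A=(p_1,\dots,p_t)$ consist of distinct points of a coset of $L$. Its *rank* $r$ is the dimension of the span of the vectors $\tilde p_i=(1,p_i)$. Its *nullity* is $j=t-r$. Let $\beta(A)$ be its number of bases, that is, of affinely independent $r$-subsets. Its *type* is the primitive rank-$j$ lattice
$$\Gamma=\Bigl\{\lambda\in\mathbb Z^t:\ \sum\lambda_i\tilde p_i=0\Bigr\}.$$
Put $\Delta=(\det\Gamma)^2$ and $Q=\Delta\,(r/t)^r$. Since $(t/r)^r\le e^j$, we have $Q\ge e^{-j}\Delta$.

For each type fix a $t\times r$ matrix $U$ whose columns form a basis of $\Gamma^\perp\cap\mathbb Z^t$. Choose its first column to be all ones and its first row to be $(1,0,\dots,0)$. A primitive lattice and its orthogonal lattice have equal determinants, so $\det U^{\mathsf T}U=\Delta$.

Every tuple of type $\Gamma$ is uniquely of the form $p_i=(U\xi)_i=\sum_aU_{ia}\xi_a$, and $\xi_1=p_1$. The vectors $\xi_2,\dots,\xi_r$ are linearly independent. They lie in $L$, because $U$ has an integer left inverse. By the Cauchy–Binet formula,
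$$\beta(A)\le\Delta.\tag{1}$$

**Lemma 4.** (a) For every $y$ and $0\le\epsilon\le1$, the set of $\xi\in G_y\times G_0^{r-1}$ with all $(U\xi)_i\in(1+\epsilon)K$ has measure at most $(1+\epsilon)^{dr}M^{3r}Q^{-d/2}$.

(b) For $t\ge2$, the sum of $\Delta^{-t}$ over all types of rank $j$ in $\mathbb Z^t$ is at most $4^{tj}$.

*Proof.* (a) The vertical parts of $\xi$ are determined by those of $r$ suitable points $(U\xi)_i$. So they have at most $M^r$ possible values. Fix one.

Each horizontal part of $(U\xi)_i$ must now lie in a set of volume at most $v=(1+\epsilon)^dM$. By (E2), we may replace these sets by the centered ball of volume $v$, say of radius $\rho$. The resulting set of $\xi$ lies in the ellipsoid $\sum_i|(U\xi)_i|^2\le t\rho^2$.

By Stirling's formula, the unit ball in dimension $N\ge4$ has volume between $N^{-1}(2\pi e/N)^{N/2}$ and $(2\pi e/N)^{N/2}$. Hence the ellipsoid has volume at most
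$$\Delta^{-d/2}\Bigl(\frac{2\pi e\,t\rho^2}{rd}\Bigr)^{rd/2}\le Q^{-d/2}(dv)^r .$$
Since $d\le M$, (a) follows.

(b) The vectors supplied by (E3) determine $\Gamma$. So the sum is at most the $j$-th power of
$$\sum_{\lambda\in\mathbb Z^t\setminus0}\|\lambda\|_\infty^{-2t}\le\sum_{s\ge1}(3s)^ts^{-2t}\le4^t.\qquad∎$$

Define the increasing function $R(r)=(e^2r)^4\exp(12r\ell^4/n)$.

**Lemma 5.** With probability at least $1-n^2e^{-n}$, the following holds for all $x\in\mathbb R^n$. Every subset of $K\cap(x+L)$ of size $t\le n/1000$, rank $r$ and nullity $j$ satisfies
$$\Delta\le R(r)\,(t/r)^r\,e^{10tj/n}.\tag{2}$$

*Proof.* We may assume $j\ge1$. Fix a type and put $\epsilon=1/r$. If the type occurs in some bucket, there are independent $\xi_2,\dots,\xi_r\in L$ for which
$$\{\xi_1\in\mathbb R^n:\ (U\xi)_i\in(1+\epsilon)K\text{ for all }i\}$$
contains a translate of $\epsilon K$.

Sum the volume of this set over independent tuples in $L$. By Lemma 3 and Lemma 4(a), integrated over $y\in\mathbb R^k/\Lambda$, the sum has expectation at most $(\det\Lambda)e^nM^{3r}Q^{-d/2}$. By Markov's inequality and $\operatorname{vol}K\ge\det\Lambda$, the type occurs with probability at most
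$$(er)^nM^{3r}Q^{-d/2}.$$

Put $Q_0=R(r)e^{10tj/n}$, so that $Q_0^{n/4}=(e^2r)^nM^{3r}e^{2.5tj}$. Since $d/2-t\ge n/4$, Lemma 4(b) gives
$$\sum_{\Gamma:\,Q>Q_0}Q^{-d/2}\le Q_0^{-n/4}\sum_\Gamma Q^{-t}\le Q_0^{-n/4}(4e)^{tj}.$$
As $4e<e^{2.5}$, each pair $(t,r)$ contributes at most $e^{-n}$ to the failure probability. ∎

## 3. Sets of small rank have few points

Let $f(r)$ be the largest size of a set of rank at most $r$ contained in some bucket $K\cap(x+L)$.

**Proposition 6.** On the event of Lemma 5,
$$f(\lfloor n/2000\rfloor)\le n\ell^{17},\qquad\text{and}\qquad f(r)=O(r)\ \text{ for }r\le n^{1/3}.$$

*Proof.* Let $X$ be a subset of a bucket, of rank at most $r\le n/2000$.

**Step 1: a crude bound.** Suppose $|X|>1000^{r-1}$. The differences of points of $X$ generate a subgroup of $L$ of rank at most $r-1$. By pigeonhole, $X$ contains $p$ and $p+1000\xi$ for some $\xi\in L\setminus0$. By convexity, $p+\xi$ lies in the same bucket. These three points have type $\mathbb Z(999,-1000,1)$, so $\Delta>10^6$, contradicting (2). Thus $f(r)\le1000^{r-1}$.

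**Step 2: a decomposition.** Put $J=\lceil12\log R(r)\rceil$. Then $J\le\ell^4$, and $J=O(\log 2r)$ when $r\le\sqrt n$. We claim:

$(*)$ No subset of $X$ with nullity $j\in[J,2J]$ has $3^j$ or more bases.

Such a subset has size at most $r+2J\le n/1000$. By (1) and (2), it has at most $R(r)e^{1.01j}$ bases. This is less than $3^j$, because $\log3-1.01>1/12$.

For $A\subset X$, let $X/A$ be the configuration of vectors $\tilde p$, $p\in X\setminus A$, taken modulo the span of $\tilde A$. A *circuit* is a minimal dependent set. Start with $A=\emptyset$. While $X/A$ has a circuit of size between $3$ and $3J$, add that circuit to $A$.

Each addition raises the nullity of $A$ by one and multiplies $\beta(A)$ by at least three. By $(*)$, the process stops after fewer than $J$ additions. So $E_0=\operatorname{span}\tilde A$ has dimension at most $3J^2$.

Let $X_0=\{p\in X:\tilde p\in E_0\}$. Divide $X\setminus X_0$ into *parallel classes* according to the line that $\tilde p$ spans modulo $E_0$. Let $P$ contain one point of each class. Every circuit of $P$ in $X/A$ has more than $3J$ elements.

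We claim that $P$ has nullity less than $J$ in $X/A$. Otherwise take $P'\subset P$ of nullity exactly $J$. Deleting an element of a circuit $J$ times in succession leaves a basis, and there are at least $3J$ choices each time. So $P'$ has at least $(3J)^J/J!\ge3^J$ bases in $X/A$. Then $A\cup P'$ violates $(*)$.

There are therefore fewer than $r+J$ classes. Each class, and also $X_0$, has rank at most $3J^2+1$. Hence
$$f(r)\le(r+J)\,f(3J^2+1).\tag{3}$$

If $r\le\sqrt n$ exceeds an absolute constant, then $3J^2+1<r$ and $(r+J)(3J^2+1)^2\le r^2$. Induction from Step 1 gives
$$f(r)=O(r^2)\qquad(r\le\sqrt n).\tag{4}$$
Applying (3) once more gives $f(\lfloor n/2000\rfloor)=O(n\ell^{16})$. This proves the first assertion.

**Step 3: the linear bound.** Let $r\le n^{1/3}$ exceed a large absolute constant. Call a parallel class *big* if its rank is at least 21. We show that there are fewer than $\sqrt r+J$ big classes.

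Suppose not. Since $P$ has nullity less than $J$, at least $\sqrt r$ big classes have independent directions modulo $E_0$. From each of these choose an independent set $X_i$ of 21 points. The space $E_i=E_0\cap\operatorname{span}\tilde X_i$ has dimension 20. The span of each pair in $\tilde X_i$ meets $E_0$ in a line, and these lines span $E_i$.

Put $s=\sqrt r/(4J^2)$ and $I(E)=\{i\ge1:E_i\subset E\}$. Choose a subspace $E\subset E_0$ maximizing $|I(E)|-s\dim E$. The value at $E_0$ is positive. So $I=I(E)$ is nonempty, and $\rho=\dim E$ lies between $20$ and $3J^2$. By maximality, for every proper subspace $E'\subset E$, at least $s$ indices $i\in I$ have $E_i\not\subset E'$.

It follows that $B=\bigcup_{i\in I}X_i$ has rank $|I|+\rho$. To construct a basis of $B$, choose $\rho$ distinct indices one at a time, with a pair from each, so that the corresponding lines are independent. At least $s-\rho\ge s/2$ indices are available each time. Then choose one point from every other $X_i$, $i\in I$. Dividing by $\rho!\le\rho^\rho$ for the order of the indices, we get
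$$\beta(B)\ge\bigl(s/(2\rho)\bigr)^{\rho}\,21^{|I|-\rho}.$$

On the other hand, $|B|=21|I|\le21r$, so (1) and (2) give $\beta(B)\le r^5\,21^{|I|+\rho}$. Hence
$$\Bigl(\frac{s}{2\cdot21^2\rho}\Bigr)^{\rho}\le r^5 .$$
The base is at least $r^{1/3}$ and $\rho\ge20$, a contradiction.

Counting the other classes separately from the big classes and $X_0$, and using (4),
$$|X|\le(r+J)f(20)+(\sqrt r+J+1)\cdot O(J^4)=O(r).\qquad∎$$

**Proof of Theorem 2.** Take $k=0$ and $\ell=\log n$, and translate $K$ to contain $0$. Apply Proposition 6 to the dilate of $K$ of volume one, which contains $K$.

Choose an integer $r=O(\delta^{-1}\log\delta^{-1})$ with $\delta(r-1)\ge2+\log r$. Then $r\le n^{1/3}$. By (E1) and the thickening argument of Lemma 5, the probability that some bucket of $K$ contains $r$ affinely independent points is at most
$$\frac{\operatorname{vol}((1+1/r)K)^r}{\operatorname{vol}(K/r)}\le(er)^ne^{-\delta n(r-1)}\le e^{-n}.$$
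Outside the two failure events, every bucket has at most $f(r)=O(r)$ points. ∎

## 4. Concentration of one class

Fix $y\in\mathbb R^k$ and $F\subset y+\Lambda$. For $x\in\mathbb T$, let $X_F(x)$ be the set of points of $K\cap((x,y)+L)$ whose vertical part lies in $F$. Put
$$N_F(x)=|X_F(x)|,\qquad v(F)=\sum_{z\in F}\operatorname{vol}_dK_z .$$

In this section, probabilities are over $L$ and a uniform $x\in\mathbb T$. Let $I_a$ be the number of affinely independent $a$-subsets of $X_F(x)$. Average one point over $x$ and apply Lemma 3 to the differences. This gives
$$\mathbb E I_a=v(F)^a/a!\qquad(0\le a\le d).\tag{5}$$

Set
$$h=\lceil n/\ell^5\rceil,\qquad\tau=h/\ell^4,\qquad D=n/(4\ell^{13}).$$
The next lemma adapts to our ensemble the Poisson approximation of Rogers, Schmidt, Kim and Klartag; see [Kl].

**Lemma 7.** If $v=v(F)\le h/100$, then $\Pr(|N_F-v|>\tau)\le5e^{-D}$.

*Proof.* For $r<h$, let $Y_r$ count the $(r+1)$-subsets of $X_F$ of rank $r$. The type of such a set is $\mathbb Z\lambda$, where $\lambda$ has sum zero and at least three nonzero entries. So $\Delta=|\lambda|^2$ is even and at least 4. Lemmas 3 and 4 give
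$$\mathbb EY_r\le M^{3r}e^{d/2}\sum_\Gamma\Delta^{-d/2}\le M^{3r}16^{r+1}(e/4)^{d/2}\le e^{-n/6}.$$
The last step uses $h\ell^4=o(n)$ and $0.45\log(4/e)>1/6$.

Let $\mathcal B$ be the event that $X_F$ is affinely dependent or has at least $h$ points. On $\mathcal B$, every independent subset of size less than $h$ lies in a set counted by $I_h$ or by some $Y_r$ with $r<h$. Hence
$$\mathbb E\Bigl[1_{\mathcal B}\sum_{a<h}I_a\Bigr]\le2^h\bigl((e/100)^h+he^{-n/6}\bigr)\le e^{-2h}.$$
Since $I_0=1$, this also gives $\Pr(\mathcal B)\le e^{-2h}$.

Off $\mathcal B$ we have $\sum_{a<h}s^aI_a=(1+s)^{N_F}$. So, by (5), for $|s|\le1$,
$$\mathbb E\bigl[(1+s)^{N_F}1_{\mathcal B^c}\bigr]\le\sum_{a<h}\frac{(sv)^a}{a!}+e^{-2h}\le e^{sv}+2e^{-2h}\le2e^{sv}.$$
Take $1+s=e^{\pm\theta}$ with $\theta=\tau/(2h)$. Markov's inequality bounds each tail on $\mathcal B^c$ by
$$2e^{\theta^2h-\theta\tau}=2e^{-\tau^2/(4h)}\le2e^{-D}.\qquad∎$$

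To control every $x$, we need exceptional sets of measure $n^{-\Omega(n)}$, which is far below $e^{-D}$. Random shifts supply the amplification, as in [R59, LL].

**Lemma 8.** Fix a torus $\mathbb T$, measurable sets $A_\omega\subset\mathbb T$ for $\omega\in\{0,1\}^b$, and $W\ge1$. Let $u_1,\dots,u_b\in\mathbb T$ be independent and uniform. With probability at least $1-2^b/W$,
$$\mu\Bigl(\bigcap_\omega\bigl(A_\omega-\textstyle\sum_j\omega_ju_j\bigr)\Bigr)\le W^{2^b}\prod_\omega\mu(A_\omega).$$

*Proof.* For a binary string $\sigma$ of length $j-1$, define recursively $A_\sigma=A_{\sigma0}\cap(A_{\sigma1}-u_j)$. The sets $A_{\sigma0}$ and $A_{\sigma1}$ depend only on $u_{j+1},\dots,u_b$. Given them, $\mu(A_\sigma)$ has mean $\mu(A_{\sigma0})\mu(A_{\sigma1})$. Apply Markov's inequality with factor $W$ to each of the $2^b-1$ strings of length less than $b$. The empty string gives the stated intersection. ∎

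## 5. The vertical lattice

Let $b=\lceil22\log\ell\rceil$, so that $2^b\ge\ell^{15}$. Fix a prime $q\in[\ell^5,2\ell^5]$. For $a\in\mathbb R^b$ put $g(a)=\gamma_b(a)/q$, and write $g(H)=\sum_{a\in H}g(a)$.

A *box* is a set $\{a_0+\sum_j\omega_js_je_j:\omega\in\{0,1\}^b\}$, where the $s_j$ are nonzero integers and the $e_j$ are the standard basis vectors.

**Lemma 9.** There is a lattice $\Lambda_1\supset\mathbb Z^b$ of index $q$ with the following properties. Let $Z$ be any coset of $\Lambda_1$, and let $S=\{a\in Z:\bigl||a|^2-b\bigr|\le6\sqrt b\}$ be its *shell*. Then:

(a) $|g(Z)-1|\le\ell^{-4}$ and $g(Z\setminus S)\le1/10$.

(b) Every $H\subset Z$ with $g(H)\ge1/10$ contains at least $2^b/20$ points of some box.

*Proof.* Take $\Lambda_1=\mathbb Z^b+\mathbb Zu/q$, where $u$ is a uniform nonzero vector modulo $q$. The dual lattice is $\Lambda_1^*=\{\xi\in\mathbb Z^b:\xi\cdot u\equiv0\bmod q\}$. It contains each $\xi\notin q\mathbb Z^b$ with probability at most $1/q$. Since $\sum_{i\in\mathbb Z}e^{-\pi^2i^2}<1.001$, some choice of $u$ satisfies
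$$\sum_{\xi\in\Lambda_1^*\setminus0}e^{-\pi^2|\xi|^2}\le1.001^b\bigl(q^{-1}+e^{-\pi^2(q^2-1)}\bigr)\le\ell^{-4}.$$

(a) By Poisson summation, every Gaussian density of covariance $\sigma^2I$ with $\sigma^2\ge1/2$ sums over $Z$ to within $q\ell^{-4}$ of $q$. This gives the first claim. For $\theta=\pm b^{-1/2}$ it also gives
$$\sum_{a\in Z}g(a)e^{\theta(|a|^2-b)}\le2(1-2\theta)^{-b/2}e^{-\theta b}\le2e^2 .$$
Hence $g(Z\setminus S)\le4e^{-4}<1/10$.

(b) Since $g(Z)\le2$, there is a coset of $\mathbb Z^b$ in $Z$ on which $H$ has conditional $g$-probability at least $1/20$. The conditional law is a product of one-dimensional laws, each with all atoms at most $0.4/0.99<1/2$.

Each of these laws has a coupling of two copies that are almost surely different. To see this, represent its atoms by arcs of a circle, and use a uniform point and its antipode. Doing this independently in each coordinate gives a random box. Every vertex has the conditional law, so the expected number of vertices in $H$ is at least $2^b/20$. ∎

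Put $g_0=(2\pi e)^{-b/2}/q$. On every shell,
$$e^{-3\sqrt b}g_0\le g(a)\le e^{3\sqrt b}g_0,\qquad |S|\le2e^{3\sqrt b}/g_0\le\ell^{37}.\tag{6}$$
Here $e^{\sqrt b}=\ell^{o(1)}$ and $11\log(2\pi e)=31.21\ldots$

## 6. Proof of Theorem 1

### 6.1 Normalization

Let
$$m=\lceil\ell^2\rceil,\qquad k=mb,\qquad\Lambda=\Lambda_1^m,\qquad V_0=\frac{h}{1000\,e^{3\sqrt b}g_0}.$$
Then $2n\ell^{31}\le V_0\le n\ell^{32}$. Choose $V\in[V_0/2,V_0]$ such that $\operatorname{vol}K/V$ is an integer.

It suffices to find a $(1/\ell)$-smooth lattice covering of density $V$. Any superlattice of index $\operatorname{vol}K/V$ then has determinant one, and it is equally smooth because it is a union of cosets.

This task is affinely invariant. Put $K$ in isotropic position, and rotate it so that the subspace in (E4) is vertical. Then rescale the horizontal coordinates so that $\operatorname{vol}K=V\det\Lambda=Vq^{-m}$. This rescaling changes neither $\pi(K)$ nor the vertical marginal.

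Let $\epsilon=n^{-2}$ and $K^\pm=(1\pm\epsilon)K$. Let $K'$ be either of these two bodies, and use the notation of §4 for $K'$.

For $z=(z_1,\dots,z_m)$ with $|z|\le\ell^3$, (E4) gives
$$\operatorname{vol}_dK'_z=(1+O(\ell^{-2}))\,V\prod_ig(z_i).$$
Section volumes are log-concave, by the Brunn–Minkowski inequality. Comparing the values at $0$ and at radius $\ell^3$ along a ray, we get for $|z|>\ell^3$
$$\operatorname{vol}_dK'_z\le Vq^{-m}e^{-\ell^3|z|/3}\le Vq^{-m}e^{-\ell^6/6}e^{-\|z\|_1}.$$
The same bound holds for $V\prod_i g(z_i)$.

A coset of $\Lambda$ consists of $q^m$ cosets of $\mathbb Z^k$, and $e^{-\|z\|_1}$ sums to at most $4^k$ on each. Therefore, uniformly in $y$ and $F\subset y+\Lambda$,
$$v(F)=(1+O(\ell^{-2}))\,V\sum_{z\in F}\prod_ig(z_i)+O(e^{-\ell^5}).\tag{7}$$
In particular, Lemma 9(a) gives
$$v(y+\Lambda)=V(1+O(\ell^{-2})).\tag{8}$$

By (E5), $\pi(2K')$ lies in the ball of radius $3n$. So it contains at most $q^m(7n)^k\le M$ points of any coset of $\Lambda$. By (8), all sections have volume at most $2V\le M$. Also $\operatorname{vol}K'\ge\det\Lambda$. Thus $K'$ is tame.

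### 6.2 Repeated slicing

**Proposition 10.** Fix $K'\in\{K^+,K^-\}$ and $y\in\mathbb R^k$. With probability at least $1-e^{-n^{1/3}}$ over $L$,
$$\mu\bigl\{x\in\mathbb T:\ |N_{y+\Lambda}(x)-V|>V/\ell\bigr\}\le n^{-9n}.$$

*Proof.* Write $y+\Lambda=Z_1\times\dots\times Z_m$, and let $S_i$ be the shell of $Z_i$. A *history* is a sequence $(H_1,\dots,H_i)$ with $0\le i\le m$ and $H_j\subset S_j$. By (6), there are at most $e^{\ell^{40}}$ histories, and they do not depend on $L$. For a history, put $B_j=H_j\cup(Z_j\setminus S_j)$.

Given $(H_1,\dots,H_{i-1})$ and $a\in S_i$, define the slice
$$F_a=B_1\times\dots\times B_{i-1}\times\{a\}\times Z_{i+1}\times\dots\times Z_m$$
and its exceptional set
$$\Omega_a=\{x\in\mathbb T:\ |N_{F_a}(x)-v(F_a)|>\tau\}.$$
By (6) and (7), $v(F_a)\le2Vg(a)+1\le h/100$.

Put $W=e^{\sqrt n}$. We make three estimates for each fixed history.

**(i) One slice.** By Lemma 7 and Markov's inequality, $\mu(\Omega_a)\le5We^{-D}$ except with probability $1/W$.

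**(ii) Many slices.** Suppose $H_i\subset S_i$ has $g(H_i)\ge1/10$. Fix a box for $H_i$ as in Lemma 9(b), with base point $a_0$ and edges $s_je_j$.

Let $\phi_1,\dots,\phi_m$ be the restrictions of $\phi$ to the factors of $\Lambda$. They are independent given $L_0$. The points of $(x,y)+L$ above $z$ have horizontal coordinate $x+\sum_j\phi_j(z_j-y_j)$ modulo $L_0$. Since $z_i=a$ throughout $F_a$,
$$\Omega_a=\Omega'_a-\phi_i(a-y_i),$$
where $\Omega'_a$ depends only on $L_0$ and the $\phi_j$ with $j\ne i$.

Condition on these data. The shifts $u_j=\phi_i(s_je_j)$ are independent and uniform. Apply Lemma 8, using $\Omega'_a$ at the vertices in $H_i$ and $\mathbb T$ at the other vertices. The common shift $\phi_i(a_0-y_i)$ does not affect the measure.

Outside an event of probability $2^b/W$ and the failure events in (i), we obtain
$$\mu\Bigl(\bigcap_{a\in H_i}\Omega_a\Bigr)\le W^{2^b}(5We^{-D})^{2^b/20}\le e^{-2^bD/40}\le e^{-n\ell^2/160}\le n^{-10n}.\tag{9}$$

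**(iii) The remainder.** Suppose $(H_1,\dots,H_m)$ has $g(H_j)<1/10$ for all $j$. Put $F_*=B_1\times\dots\times B_m$. Each $g(B_j)$ is at most $1/5$, so (7) gives
$$v(F_*)\le2V5^{-m}+O(e^{-\ell^5})\le e^{-\ell^2}.$$
Let $r_0=\lfloor n/2000\rfloor$. By (5) and Markov's inequality, except with probability $1/W$,
$$\mu\{x:\ X_{F_*}(x)\text{ has rank at least }r_0\}\le We^{-\ell^2r_0}\le n^{-10n}.\tag{10}$$

Take a union bound over all histories and slices, and include the event of Lemma 5 for $K'$. Since $\ell\le n^{1/100}$, the total failure probability is at most
$$e^{\ell^{40}}(\ell^{37}+2^b+1)/W+n^2e^{-n}\le e^{-n^{1/3}}.$$

Assume that no failure occurs. The union of all the sets in (9) and (10) has measure at most $n^{-9n}$. Let $x$ lie outside this union.

Build a history from $x$ as follows. Given $H_1,\dots,H_{i-1}$, set
$$H_i=\{a\in S_i:x\in\Omega_a\}.$$
Then $g(H_i)<1/10$, since otherwise $x$ would lie in one of the sets in (9).

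This history partitions $y+\Lambda$ into the remainder $F_*$ and the slices $F_a$ with $1\le i\le m$ and $a\in S_i\setminus H_i$. On each of these slices, the count is within $\tau$ of $v(F_a)$. The set $X_{F_*}(x)$ has rank less than $r_0$, so Proposition 6 bounds its size by $n\ell^{17}$. Therefore
$$|N_{y+\Lambda}(x)-v(y+\Lambda)|\le\tau\sum_i|S_i|+n\ell^{17}+1.$$

By (6) and the definition of $V_0$,
$$\tau\sum_i|S_i|\le2000\,m\,e^{6\sqrt b}\,V_0/\ell^4=V\ell^{-2+o(1)}.$$
Together with (8) and $V\ge n\ell^{31}$, this proves the proposition. ∎

### 6.3 From almost every translate to every translate

Apply Proposition 10 to both bodies $K^\pm$ and to representatives of the $n^{3k}\le M$ cosets of $\Lambda$ in $n^{-3}\Lambda$. Changing a representative only translates the exceptional set in $\mathbb T$. So, with probability $1-o(1)$, the conclusion holds for both bodies and all $y\in n^{-3}\Lambda$.

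Let $C=\frac\epsilon2K_0\subset\mathbb R^d$. By (E4), $M^{-1}\le\operatorname{vol}_dK_0\le M$. Hence $\operatorname{vol}_dC\ge n^{-3n}$, and (E5) gives $\operatorname{vol}_d(C-C)=o(1)$. By (E1), the set $C$ injects into $\mathbb T$ with probability $1-o(1)$.

Fix a lattice $L$ with both properties. Let $p\in\mathbb R^n$, and fix a sign.

The set $\pi(K)$ contains the unit ball, and $n^{-3}\Lambda$ has covering radius at most $\sqrt k\,n^{-3}\le\epsilon/2$. So some $u_0\in\frac\epsilon2K$ satisfies $\pi(p\pm u_0)\in n^{-3}\Lambda$.

Let $u$ range over $u_0+(C\times\{0\})\subset\epsilon K$. The vertical coordinate of $p\pm u$ stays fixed. Its horizontal coordinate ranges over a subset of $\mathbb T$ of measure at least $n^{-3n}>n^{-9n}$, so some choice avoids the exceptional set. Thus there are $u^+,u^-\in\epsilon K$ with
$$|K^+\cap(p+u^++L)|\le(1+1/\ell)V,\qquad|K^-\cap(p-u^-+L)|\ge(1-1/\ell)V.$$

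By convexity, $K+u^+\subset K^+$ and $K^-+u^-\subset K$. Therefore
$$(1-1/\ell)V\le|K\cap(p+L)|\le(1+1/\ell)V$$
for every $p\in\mathbb R^n$. This proves Theorem 1. ∎

## References

[BLL] H. J. Brascamp, E. H. Lieb, J. M. Luttinger, *A general rearrangement inequality for multiple integrals*, J. Funct. Anal. 17 (1974).

[BV] E. Bombieri, J. Vaaler, *On Siegel's lemma*, Invent. Math. 73 (1983).

[EK] R. Eldan, B. Klartag, *Pointwise estimates for marginals of convex bodies*, J. Funct. Anal. 254 (2008).

[GHK] V. Guruswami, J. Håstad, S. Kopparty, *On the list-decodability of random linear codes*, STOC 2010.

[Kl] B. Klartag, *Poisson approximation of random lattices*, arXiv:2605.10479.

[KLS] R. Kannan, L. Lovász, M. Simonovits, *Isoperimetric problems for convex bodies and a localization lemma*, Discrete Comput. Geom. 13 (1995).

[KM] Kumar, Mon, *List decoding, linear hashing, and Furstenberg over $\mathbb F_q$*, 2026 (as quoted in [Lu]).

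[LL] H. Li, X. Liu, *Nearly sharp bounds for lattice coverings by convex bodies*, arXiv:2607.28429.

[Lu] B. Lund, *Two-sided linear hashing and quadratic density bounds for smooth lattice coverings*, arXiv:2609.20351.

[OA] OpenAI, *A single-lattice covering bound of order $n\log n$*, preprint, September 2026.

[ORW] O. Ordentlich, O. Regev, B. Weiss, *Bounds on the density of smooth lattice coverings*, arXiv:2311.04644.

[R55] C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).

[R59] C. A. Rogers, *Lattice coverings of space*, Mathematika 6 (1959).

[RS] C. A. Rogers, G. C. Shephard, *The difference body of a convex body*, Arch. Math. 8 (1957).

[TH] V. Y. F. Tan, M. Hayashi, *Analysis of remaining uncertainties and exponents under various conditional Rényi entropies*, arXiv:1605.09551.

[ZV] Y. Zhang, S. Vatedka, *List decoding random Euclidean codes and infinite constellations*, IEEE Trans. Inform. Theory 68 (2022), 7753–7786.
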